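\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rek}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cK}{\mathcal{K}}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\ord}{ord}
\numberwithin{equation}{section}

\begin{document}

\title[Convolving families and central non-vanishing]
{Convolving families of $L$-functions:\\ density-one non-vanishing for $\GL_3\times\GL_2$}
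\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Let $\F$ be the family of holomorphic newforms of prime level and trivial
character, and let $\G$ be the family of adjoint lifts to $\GL_3$ of
holomorphic newforms of prime level and arbitrary character. The product rule of
Due\~nez and Miller assigns orthogonal symmetry to the degree six family
$\F\times\G$. The Katz--Sarnak density conjecture then predicts that almost
every member of even sign is non-zero at the central point. We prove this
prediction unconditionally, provided the weights interlace and the levels in
$\G$ grow like a small power of those in $\F$. The average analytic rank of the
members of even sign tends to zero. The proof uses the two families in different
ways. One vanishing central value forces the vanishing of many Galois
conjugates, and a theorem on permutation groups lets us conjugate the member of
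$\G$ while fixing the member of $\F$. An average over $\F$ shows that these
conjugates, once mollified, are uncorrelated, so that they rarely vanish
together.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preliminaries}\ \\

Katz and Sarnak \cite{KaSa} conjectured that the zeros near the central point in
a family of $L$-functions are distributed like the eigenvalues near $1$ in a
large unitary, symplectic or orthogonal group. Due\~nez and Miller \cite{DM}
encoded the three possibilities by a constant $c_\F\in\{0,1,-1\}$ and showed,
under natural hypotheses, that it is multiplicative under Rankin--Selberg
convolution: $c_{\F\times\G}=c_\F c_\G$. (See \cite{SST} for the interpretation
of $c_\F$ as a Frobenius--Schur indicator.) They also showed that a convolved
family has rank zero, in the sense that its $1$-level density shows no forced
central zeros. In arithmetic terms, the resulting prediction is that for almost
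all pairs $(f,g)$ the value $L(1/2,f\times g)$ vanishes only if the sign of the
functional equation is $-1$.

Statistics of zeros are known only for test functions with restricted Fourier
support, and restricted support does not give this conclusion. For even newforms
of large level, Iwaniec, Luo and Sarnak \cite{ILS} obtain non-vanishing for a
proportion $9/16$ under the Generalized Riemann Hypothesis (GRH). Averaging over
the level enlarges the support \cite{BCL,CLM}, again under GRH, but it remains
bounded. Mollifiers give unconditional results of the same nature: a proportion
$1/2$ for even newforms \cite{IS}, and a positive proportion for their
convolutions with a fixed form on $\GL_2$ \cite{KMV2}. For $\GL_3\times\GL_2$ in
the level aspect, the published results we know of, such as \cite{Kh}, rest on
first moments. They produce non-zero central values, but not a positive
proportion of them.

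Density one has been reached for Dirichlet twists of a fixed elliptic curve, by
Rohrlich \cite{Ro} and Chinta \cite{Ch}. They use the fact that central
vanishing is invariant under Galois conjugation, and compute a first moment
(mollified, in \cite{Ch}) over a Galois orbit of characters. There is no
summation formula for the Galois orbit of a newform. The starting point of this
paper is that in a convolved family none is needed, because one can average over
the \emph{other} family. We use this to prove the predicted non-vanishing in an
orthogonal family of degree six.

\subsection{The Two Families}\ \\

Fix an integer $\kappa\ge2$ and an even integer $k$ with
\begin{equation}\label{eq:weights}
2\ \le\ k\ \le\ 2\kappa-2 .
\end{equation}
For instance, we may take $k=\kappa=2$.

\begin{defi}
Let $\F_Q$ be the set of newforms $f$ of weight $k$, trivial character and prime
level $q\in[Q,2Q]$. Let $\G_P$ be the set of newforms $h$ of weight $\kappa$,
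arbitrary character and prime level $p\in[P,2P]$. To a pair $(f,h)$ we attach
$L(s,\Ad h\times f)$, where $\Ad h$ is the adjoint lift of $h$ to $\GL_3$. The
pair is \emph{even} if this $L$-function has root number $+1$.
\end{defi}

Here $\Ad h$ is the symmetric square of $h$, twisted so as to be self-dual. The
forms $f$ have symmetry constant $-1$ and the lifts $\Ad h$ have symmetry
constant $1$, so the product rule gives orthogonal symmetry. This is a
level-aspect analogue of the family $\mathrm{sym}^2\times\mathrm{sym}^1$ in
\cite[\S6]{DM}. All proportions below are taken with respect to counting
measure.

Throughout, we fix $0<\delta<1/20$, take $Q$ large, and assume
\begin{equation}\label{eq:range}
\exp\big((\log\log Q)^5\big)\ \le\ P\ \le\ Q^{\delta}.
\end{equation}
We set
\begin{equation}
y\ =\ \exp\big((\log P)^{1/2}\big),\qquad z\ =\ \exp\big((\log P)^{3/4}\big).
\end{equation}

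\begin{defi}
A quantity is \emph{small} if it is $O\big(\exp(-(\log P)^{1/4}/C)\big)$ for
some $C>0$, where $C$ and the implied constant depend only on $k$, $\kappa$ and
$\delta$.
\end{defi}

By \eqref{eq:range}, a small quantity stays small when multiplied by a fixed
power of $\log Q$.

\subsection{Main Results}\ \\

\begin{thm}\label{thm:main}
Assume \eqref{eq:weights} and \eqref{eq:range}. Among the even pairs
$(f,h)\in\F_Q\times\G_P$, the proportion with $L(1/2,\Ad h\times f)=0$ is small.
Consequently, for some $C>0$,
\begin{equation}\label{eq:half}
\frac{\#\{(f,h)\in\F_Q\times\G_P:\ L(\frac12,\Ad h\times f)\ne0\}}{|\F_Q|\,|\G_P|}
\ =\ \frac12+O\Big(e^{-(\log P)^{1/4}/C}\Big).
\end{equation}
\end{thm}

The rate of convergence is good enough to control the order of vanishing.

\begin{cor}\label{cor:rank}
The average of $\ord_{s=1/2}L(s,\Ad h\times f)$ over the even pairs in
$\F_Q\times\G_P$ is small. In particular it tends to $0$.
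\end{cor}

A statement of density one can be combined with any other non-vanishing theorem.
Here is an example.

\begin{cor}\label{cor:triple}
Let $k=2$. For a proportion at least $7/16-o(1)$ of the pairs in
$\F_Q\times\G_P$, the triple product $L(s,h\times\bar h\times f)$ has a simple
zero at $s=1/2$.
\end{cor}

Call $h\in\G_P$ \emph{generic} if its character has order greater than $2$. The
analytic part of the proof is the following statement about arbitrary sets of
forms.

\begin{thm}\label{thm:many}
Let $p\in[P,2P]$ be prime, and let $\B$ be any set of at least $y$ pairwise
non-isomorphic representations $\Ad h$, with $h\in\G_P$ generic of level $p$. The
proportion of $f\in\F_Q$ such that $L(s,\Pi\times f)$ has root number $+1$ and
vanishes at $s=1/2$ for every $\Pi\in\B$ is small, uniformly in $p$ and $\B$.
\end{thm}

To deduce Theorem \ref{thm:main} we take for $\B$ a set of Galois conjugates of
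$\Ad h$. The automorphisms used must fix $f$. On the other hand $\B$ must not
depend on $f$, and very little is known about Hecke fields. We meet both
requirements by means of composition factors. The character of $h$ usually
provides a cyclic field of large prime degree $r$, while $\Z/r\Z$ is a
composition factor of the Galois group attached to $f$ for only $O(\log Q)$
primes $r$.

\begin{rek}
No unproved hypothesis is used. The group-theoretic input, Theorem
\ref{thm:length}, depends on the classification of finite simple groups.
\end{rek}

\begin{rek}
We prove one consequence of the density conjecture, not the conjecture itself.
For the remaining pairs, of sign $-1$, it predicts a simple central zero almost
always. We do not prove this, since the vanishing of the derivative is not known
to be Galois invariant. The method also needs $h$ and its character to vary, and
it says nothing about a fixed $h$.
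\end{rek}

In \S\ref{sec:nt} and \S\ref{sec:groups} we collect what we need from number
theory and group theory. In \S\ref{sec:moll} we construct a mollified average of
central values and bound its variance in the Sato--Tate model. The main results
are proved in \S\ref{sec:proofs}, using an estimate for sums of Kloosterman sums
which is established in \S\ref{sec:level}. Appendix \ref{sec:app} contains an
elementary lemma on orders of characters.

Below, $\ell$ always denotes a prime. We fix $\eta>0$, sufficiently small in
terms of $\delta$. The constant in an exponent $O(\eta)$ is absolute, $C$ denotes
a constant that may change from line to line, and $B$ denotes a constant that may
be taken as large as we please. Terms of size $O(Q^{-B})$ are called negligible.

\section{Number Theory Review}\label{sec:nt}

\subsection{The Convolved $L$-functions}\ \\

Let $h\in\G_P$ be generic, of level $p$ and character $\chi$. At $p$, its
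Langlands parameter restricts to inertia as $\chi\oplus1$. If $h$ were isomorphic
to its twist by a non-trivial quadratic character, that character would have
conductor $p$ and would equal $\chi$. So $h$ has no such self-twist, and
$\Pi=\Ad h$ is cuspidal \cite{GJ}. It is self-dual and tempered, and has
conductor $p^2$. Its parameter at $p$ restricts to inertia as
$\chi\oplus1\oplus\bar\chi$, so $\Pi$ determines the pair $\{\chi,\bar\chi\}$.

Let $\alpha_1(\ell),\alpha_2(\ell),\alpha_3(\ell)$ be the Satake parameters of
$\Pi$, equal to $1,0,0$ when $\ell=p$. Define a multiplicative function
$A(a,n)=A_\Pi(a,n)$ by letting $A(\ell^i,\ell^j)$ be the Schur polynomial
$s_{(i+j,i)}$ in these parameters. Then $A$ is real,
$|A(\ell^i,\ell^j)|\le(1+i+j)^3$, and $A(\ell,1)=A(1,\ell)$ for $\ell\ne p$. For
$f\in\F_Q$ of level $q$, with normalized Hecke eigenvalues $\lambda_f(n)$,
Cauchy's identity gives
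\begin{equation}\label{eq:dirichlet}
L(s,\Pi\times f)\ =\ \sum_{(a,q)=1}\ \sum_{n\ge1}\frac{A(a,n)\lambda_f(n)}{(a^2n)^s}.
\end{equation}
This function is entire and has conductor $q^3p^4$. Its gamma factor
$L_\infty(s)$ depends only on $k$ and $\kappa$, and is holomorphic for
$\Re s>-1/2$.

\begin{lem}\label{lem:sign}
The root number of $L(s,\Pi\times f)$ is $-\varepsilon(f)$, where
$\varepsilon(f)$ is the root number of $L(s,f)$.
\end{lem}

\begin{proof}
At $q$, the representation $\Pi$ is unramified with trivial central character,
so the local sign is $\varepsilon_q(f)^3=\varepsilon_q(f)$. At $p$ it is
$\chi(-1)^2=1$. Write $[m]$ for the parameter of the discrete series of weight
$m$, which has root number $i^m$. By \eqref{eq:weights} the archimedean parameter
of $\Pi\times f$ is $[2\kappa+k-2]\oplus[2\kappa-k]\oplus[k]$. Its root number is
$-i^k=-\varepsilon_\infty(f)$.
\end{proof}

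Each value of $\varepsilon(f)$ is taken by $(k-1)q/24+O(q^{5/6})$ newforms of
prime level $q$ \cite[Corollary 2.14]{ILS}. All but $O(1/P)$ of the forms in
$\G_P$ are generic. Thus $|\F_Q|\asymp Q^2/\log Q$, and the proportion of even
pairs differs from $1/2$ by a small quantity.

Condition \eqref{eq:weights} says that the highest weights
$(\kappa-2,0,2-\kappa)$ of $\Pi$ and $(k/2-1,1-k/2)$ of $f$ interlace, and $s=1/2$
is then a critical point. Raghuram \cite[Theorem 1.1]{Ra} proved that in this
situation $L(1/2,\Pi\times f)$, divided by certain non-zero periods, is
$\Aut(\C)$-equivariant. The archimedean non-vanishing hypothesis in that theorem
was proved by Sun \cite{Su}. We need only the following consequence.

\begin{thm}[Raghuram, Sun]\label{thm:galois}
Assume \eqref{eq:weights}. Let $f\in\F_Q$, let $h\in\G_P$ be generic, and let
$\sigma\in\Aut(\C)$. If $L(1/2,\Ad h\times f)=0$, then
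$L(1/2,\Ad h^\sigma\times f^\sigma)=0$.
\end{thm}

We also use the following unconditional case of the log-free zero density
estimate of \cite[\S1]{BTZ}.

\begin{thm}[Brumley, Thorner, Zaman]\label{thm:density}
There is an absolute constant $C_0$ with the following property. Let $\pi_0$ be
the trivial representation of $\GL_1$, or a unitary cuspidal representation of
$\GL_3$ with trivial central character and analytic conductor at most $N$. Let
$\pi$ run over all such representations of $\GL_3$. For $T\ge1$ and
$1/2\le\sigma\le1$, the functions $L(s,\pi\times\pi_0)$ have in total
$O\big((NT)^{C_0(1-\sigma)}\big)$ zeros with $\Re s\ge\sigma$ and $|\Im s|\le T$.
\end{thm}

\subsection{The Spectrum of $\Gamma_0(c)$}\ \\

We write $\int_{(c)}du$ for the sum over orthonormal bases of holomorphic cusp
forms (of all even weights) and Maass cusp forms on $\Gamma_0(c)$, together with
the integral over the Eisenstein series. Let $t_u$ be the spectral parameter of
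$u$, with $t_u=i(l-1)/2$ in weight $l$, and let $\rho_u(n)$ be its Fourier
coefficients, normalized as in the Kuznetsov formula. For
$\Phi\in C_c^\infty(0,\infty)$ and $m,n\ge1$ that formula
\cite[Theorem 1]{DI} reads
\begin{equation}\label{eq:kuz}
\sum_{q\ge1}\frac{S(m,n;cq)}{cq}\,\Phi\Big(\frac{\sqrt{mn}}{cq}\Big)
\ =\ \int_{(c)}\widehat\Phi(u)\,\overline{\rho_u(m)}\rho_u(n)\,du,
\end{equation}
where $\widehat\Phi(u)=\int_0^\infty\Phi(x)\cJ_u(x)\,dx/x$. Up to constants of
fixed modulus, $\cJ_u(x)$ is $J_{l-1}(4\pi x)$ in weight $l$, and
$(J_{2it_u}-J_{-2it_u})(4\pi x)/\sinh\pi t_u$ otherwise. Uniformly in $u$ we have
$\cJ_u(x)\ll1$ for $x\gg1$, and Bessel's equation gives
\begin{equation}\label{eq:bessel}
\cD\cJ_u=-4t_u^2\cJ_u,\qquad \cD=(x\partial_x)^2+16\pi^2x^2 .
\end{equation}
For $T\ge1$, the spectral large sieve \cite[Theorem 2]{DI} states that
\begin{equation}\label{eq:sieve}
\int_{(c),\,|t_u|\le T}\Big|\sum_{n\le N}\gamma_n\rho_u(n)\Big|^2du\ \ll\
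\Big(T^2+\frac{N^{1+\eta}}c\Big)\sum_{n\le N}|\gamma_n|^2 .
\end{equation}

The spectrum can be arranged according to the automorphic representations $\pi$
of $\mathrm{PGL}_2$, cuspidal or unitary Eisenstein, of conductor $c'$ dividing
$c$. Let $\rho_\pi\lambda_\pi(n)$, with $\lambda_\pi(1)=1$, be the coefficients
of the newform of $\pi$, normalized at level $c'$. Explicit orthonormal bases of
oldforms are given in \cite[\S5]{BM} for cusp forms and in \cite[\S8]{Yo} for
Eisenstein series. Each basis element is a combination, with coefficients
$O(c^\eta)$, of the translates with Fourier coefficients
$\rho_\pi\sqrt d\,\lambda_\pi(n/d)$, for $d\mid c/c'$. Hence
\begin{equation}\label{eq:old}
\sum_{u\in\pi}\Big|\sum_n\gamma_n\rho_u(n)\Big|^2\ \ll\
c^{O(\eta)}|\rho_\pi|^2\sum_{d\mid c}d\,\Big|\sum_n\gamma_{dn}\lambda_\pi(n)\Big|^2 .
\end{equation}
Towards the Ramanujan conjecture for $\pi$ we use only the classical exponent
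$1/4$.

\section{Group Theory Review}\label{sec:groups}

The following bound is proved in \cite{GPRV}. With an unspecified constant it is
due to Pyber \cite{Py}.

\begin{thm}\label{thm:length}
A primitive permutation group of degree $n\ge2$ has composition length at most
$\frac83\log_2n$.
\end{thm}

\begin{lem}\label{lem:transitive}
The composition factors of a transitive permutation group $G$ of degree $n$ fall
into at most $\frac83\log_2n$ isomorphism classes.
\end{lem}

\begin{proof}
We use induction on $n$, and may assume that $G$ is imprimitive. Choose a system
of minimal blocks, of size $b$ with $1<b<n$. The stabilizer of a block induces on
it a primitive group $H$ of degree $b$, which up to isomorphism does not depend
on the block. Let $K$ be the kernel of the action on the set of blocks. On each
block $K$ induces a normal subgroup of $H$, and $K$ is a subdirect product of
these subgroups. So every composition factor of $K$ is one of $H$. Apply Theorem
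\ref{thm:length} to $H$, and the inductive hypothesis to $G/K$, which is
transitive of degree $n/b$.
\end{proof}

\begin{defi}
For a prime $r$, let $\Omega_r\subset\C$ be the compositum of all finite Galois
extensions of $\Q$ whose Galois group does not have $\Z/r\Z$ as a composition
factor.
\end{defi}

This property of groups passes to subdirect products and to quotients. Hence
$\Omega_r$ contains no cyclic extension of $\Q$ of degree $r$.

\begin{lem}\label{lem:fields}
{\rm(i)} For each $f\in\F_Q$, the Hecke field $\Q(f)$ lies in $\Omega_r$ for all
but $O(\log Q)$ primes $r$.

{\rm(ii)} Let $h\in\G_P$ have a character of order $m$, and let $r$ be an odd
prime dividing $\varphi(m)$. There are $\sigma_1,\dots,\sigma_r\in\Aut(\C)$, all
fixing $\Omega_r$ pointwise, such that the representations $\Ad h^{\sigma_i}$ are
pairwise non-isomorphic.
\end{lem}

\begin{proof}
(i) The field $\Q(f)$ has degree $O(Q)$. Apply Lemma \ref{lem:transitive} to the
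Galois group of its normal closure.

(ii) Let $\chi$ be the character of $h$. Since $m>2$, the form $h$ and its
conjugates are generic. The $m$-th cyclotomic field contains a cyclic extension
$E/\Q$ of degree $r$, which is real because $r$ is odd. As $E\cap\Omega_r=\Q$,
the $r$ elements of $\Gal(E/\Q)$ extend to automorphisms $\sigma_i$ of $\C$
fixing $\Omega_r$. The character of $h^{\sigma_i}$ is $\sigma_i\circ\chi$. If
$\Ad h^{\sigma_i}\simeq\Ad h^{\sigma_j}$, then
$\sigma_i\circ\chi=(\sigma_j\circ\chi)^{\pm1}$. Thus $\sigma_i$ and $\sigma_j$
agree on the real field $E$, and $i=j$.
\end{proof}

\section{Mollified Central Values}\label{sec:moll}

In this section and in \S\ref{sec:level} we fix $p$ and $\B$ as in Theorem
\ref{thm:many}. For an Euler product $L(s)$, we write $L^\flat(s)$ for the
product of the factors at the primes $\ell\le z$, and $L^\sharp=L/L^\flat$.

We first pass to a subset of $\B$ whose members are uncorrelated at the primes
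beyond $z$. The step from a zero-free region to a short Euler product is
standard; compare \cite[\S8]{GS}.

\begin{lem}\label{lem:select}
There are $\Pi_1,\dots,\Pi_R\in\B$, with $R\ge\sqrt y$, with the following
property. If $L(s)$ is one of the functions $L(s,\Pi_i)$ or
$L(s,\Pi_i\times\Pi_j)$, $i\ne j$, then $L^\sharp(s)-1$ is small, uniformly for
$|\Re s-1|\le2/\log z$ and $|\Im s|\le P/2$.
\end{lem}

\begin{proof}
Put $\theta=1/(12C_0\sqrt{\log P})$, and consider the region
$\Re s\ge1-\theta$, $|\Im s|\le P$. Apply Theorem \ref{thm:density} with
$N\asymp P^2$ and $T=P$. For each $\pi_0$, trivial or in $\B$, there are
$O(P^{3C_0\theta})=O(y^{1/4})$ members $\Pi$ of $\B$ for which
$L(s,\Pi\times\pi_0)$ has a zero in the region. Choosing members one at a time,
we find $R\ge\sqrt y$ of them such that none of the functions $L(s)$ in the
statement has a zero there.

Each such $L(s)$ is entire, has Euler parameters of modulus at most $1$, and is
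$O(P^C)$ for $\Re s\ge1/2$, $|\Im s|\le P$. By the Borel--Carath\'eodory theorem,
$\log L(s)\ll\theta^{-1}\log P$ for $\Re s\ge1-\theta/2$, $|\Im s|\le P-2$. Write
$\log L(s)=\sum_n\gamma_nn^{-s}$. For $s$ as in the statement, Perron's formula
gives, with a small error,
\[
\sum_{n\le z}\frac{\gamma_n}{n^s}\ =\
\frac1{2\pi i}\int_{3/\log z-iP/4}^{3/\log z+iP/4}\log L(s+w)\,z^w\,\frac{dw}w .
\]
Move the contour to $\Re w=-\theta/4$. The residue is $\log L(s)$, and the new
contour contributes $O\big((\log P)^C(z^{-\theta/4}+P^{-1})\big)$, which is
small. The left side is $\log L^\flat(s)+O(z^{-1/3})$.
\end{proof}

Next we set up the model. For each prime $\ell$ let $\beta_\ell^{\pm1}$ be the
eigenvalues of a Haar-random element of $\mathrm{SU}(2)$, independently for
different $\ell$. Define a random multiplicative function by
$\lambda(\ell^j)=\beta_\ell^j+\beta_\ell^{j-2}+\dots+\beta_\ell^{-j}$. The
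$\lambda(n)$ are real and orthonormal, and satisfy
\begin{equation}\label{eq:hecke}
\lambda(b)\lambda(n)\ =\ \sum_{e\mid(b,n)}\lambda(bn/e^2).
\end{equation}
We write $\E$ for the expectation and $\|\cdot\|_j$ for the $L^j$ norm. For
$1\le i\le R$ let $A_i=A_{\Pi_i}$, let $\alpha_{i,\nu}(\ell)$ be the Satake
parameters of $\Pi_i$, and put
\[
\cL_i(s)\ =\ \prod_\ell\prod_{\nu=1}^3\prod_\pm
\big(1-\alpha_{i,\nu}(\ell)\beta_\ell^{\pm1}\ell^{-s}\big)^{-1}
\ =\ \sum_{a,n\ge1}\frac{A_i(a,n)\lambda(n)}{(a^2n)^s}.
\]
Let $G(u)=e^{u^2}L_\infty(1/2+u)/L_\infty(1/2)$ and
$V(x)=\frac1{2\pi i}\int_{(2)}G(u)x^{-u}\,du/u$, so that
$x^jV^{(j)}(x)\ll_j(1+x)^{-B}$. For every \emph{integer} $q\in[Q/2,3Q]$, prime or
not, put $N_q=q^{3/2}p^2$ and
\begin{equation}\label{eq:S}
S_{i,q}\ =\ \sum_{a,n}\frac{A_i(a,n)\lambda(n)}{a\sqrt n}\,V\Big(\frac{a^2n}{N_q}\Big)
\ =\ \frac1{2\pi i}\int_{(2)}\cL_i(\tfrac12+u)G(u)N_q^u\,\frac{du}u .
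\end{equation}

Our mollifier is a truncated finite Euler product, in the spirit of \cite{RaSo}.
Fix a smooth real function $U$ on $[0,\infty)$, equal to $1$ on $[0,1]$ and
supported in $[0,2]$, with Mellin transform $\widetilde U$. Write
$1/\cL_i^\flat(s)=\sum_n\mu_i(n)n^{-s}$ and put
\begin{equation}\label{eq:M}
M_i\ =\ \sum_n\frac{\mu_i(n)}{\sqrt n}\,U\Big(\frac n{Q^\eta}\Big)
\ =\ \frac1{2\pi i}\int_{(2)}\frac{\widetilde U(w)Q^{\eta w}}{\cL_i^\flat(\frac12+w)}\,dw .
\end{equation}
Each $\mu_i(n)$ is a linear combination of the $\lambda(b)$ with $b\mid n$. By
orthonormality its coefficients are at most $\sup|\mu_i(n)|\le d_6(n)$. Hence
\begin{equation}\label{eq:Mcoeff}
M_i\ =\ \sum_{b\le2Q^\eta}m_i(b)\lambda(b),\qquad\sum_b|m_i(b)|\ \ll\ Q^\eta .
\end{equation}
Finally, define
\begin{equation}\label{eq:Y}
Y_q\ =\ \frac1R\sum_{i=1}^RS_{i,q}M_i\ -\ 1\ =\ \sum_{n\ge1}\xi_q(n)\lambda(n),
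\end{equation}
where the real numbers $\xi_q(n)$ are obtained by expanding with
\eqref{eq:hecke}.

\begin{prop}\label{prop:model}
The quantity $\sum_n\xi_q(n)^2=\E\,Y_q^2$ is small, uniformly for
$q\in[Q/2,3Q]$.
\end{prop}

\begin{proof}
Write $X_i=S_{i,q}M_i$. We show that $\E X_i-1$ is small, that $\E X_iX_j-1$ is
small for $i\ne j$, and that $\E X_i^2\ll(\log Q)^C$. Since $1/R$ is small, the
proposition follows on expanding $Y_q^2$.

\emph{The primes up to $z$.} Let $\Re w\ge-1/\log z$ and $\ell\le z$, so that
$|\ell^{-w}|\ll1$. As $\E\lambda(\ell)=0$, the Euler factor of $\cL_i(1/2+w)$ at
$\ell$ and its inverse both have fourth absolute moment $1+O(1/\ell)$. By
independence,
\begin{equation}\label{eq:fourth}
\big\|\cL_i^\flat(\tfrac12+w)^{\pm1}\big\|_4\ \ll\ (\log z)^C\qquad(\Re w\ge-1/\log z).
\end{equation}
Move the contour in \eqref{eq:M} to $\Re w=-1/\log z$. Since $Q^{-\eta/\log z}$
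is small, so is $\|M_i-\cL_i^\flat(1/2)^{-1}\|_4$. Therefore
\begin{equation}\label{eq:mollifies}
\|M_i\|_4\ll(\log Q)^C,\qquad\text{and}\qquad
\big\|M_i\cL_i^\flat(\tfrac12)-1\big\|_2\ \text{ is small.}
\end{equation}

\emph{The primes beyond $z$.} The mollifiers depend only on the $\beta_\ell$ with
$\ell\le z$. So \eqref{eq:S} gives
\begin{equation}\label{eq:double}
\E X_iX_j\ =\ \frac1{(2\pi i)^2}\int_{(2)}\int_{(2)}
Z^\flat(u,v)Z^\sharp(u,v)G(u)G(v)N_q^{u+v}\,\frac{du\,dv}{uv},
\end{equation}
where
\[
Z^\flat=\E\big[M_iM_j\,\cL_i^\flat(\tfrac12+u)\cL_j^\flat(\tfrac12+v)\big],\qquad
Z^\sharp=\E\big[\cL_i^\sharp(\tfrac12+u)\cL_j^\sharp(\tfrac12+v)\big].
\]
By \eqref{eq:fourth} and \eqref{eq:mollifies}, $Z^\flat\ll(\log Q)^C$ for
$\Re u,\Re v\ge-1/\log z$, and $Z^\flat(0,0)-1$ is small. The function $Z^\sharp$
is an Euler product, in which terms of odd degree vanish by the symmetry
$\beta_\ell\mapsto-\beta_\ell$. For $\Re u,\Re v\ge-1/10$ and $\ell\ne p$ its
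factor at $\ell$ is
\[
1+\frac{A_i(1,\ell)}{\ell^{1+2u}}+\frac{A_j(1,\ell)}{\ell^{1+2v}}
+\frac{A_i(1,\ell)A_j(1,\ell)}{\ell^{1+u+v}}+O(\ell^{-8/5}),
\]
and its factor at $p>z$ is $1+O(p^{-4/5})$. Hence in this region
\begin{equation}\label{eq:Zsharp}
Z^\sharp=L^\sharp(1+2u,\Pi_i)L^\sharp(1+2v,\Pi_j)
L^\sharp(1+u+v,\Pi_i\times\Pi_j)\big(1+O(z^{-1/2})\big),
\end{equation}
the last factor being holomorphic.

\emph{Conclusion.} Move both contours in \eqref{eq:double} to real part
$1/\log Q$. There the Euler products in \eqref{eq:Zsharp} converge absolutely and
are $O((\log Q)^C)$. This gives the bound for $i=j$.

Let $i\ne j$. By the decay of $G$ we may truncate both integrals at height
$\log Q$, which is less than $P/4$. Move the $u$-contour to $\Re u=-1/\log z$,
and then move the $v$-contour in the residue at $u=0$ to $\Re v=-1/\log z$. By
Lemma \ref{lem:select}, $Z^\sharp-1$ is small throughout. The horizontal segments
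are negligible. The new vertical segments contribute
$O\big((\log Q)^CN_q^{-1/\log z}\big)$, which is small. What remains is
$Z^\flat(0,0)Z^\sharp(0,0)$, which differs from $1$ by a small quantity.

The same argument in one variable treats $\E X_i$. In that case
$Z^\flat=\E[M_i\cL_i^\flat(1/2+u)]$ and
$Z^\sharp=L^\sharp(1+2u,\Pi_i)(1+O(z^{-1/2}))$.
\end{proof}

\section{Proof of the Main Results}\label{sec:proofs}

\subsection{Preliminaries}\ \\

For $f\in\F_Q$ of level $q$, put
\[
Y(f)\ =\ \sum_n\xi_q(n)\lambda_f(n).
\]
This sum has length greater than $q^{3/2}$, while there are only $O(q)$ forms of
level $q$. The next proposition, which we prove in \S\ref{sec:level}, says that
the model nevertheless controls $Y(f)$ on average over the level.

\begin{prop}\label{prop:level}
We have
\[
\sum_{f\in\F_Q}Y(f)^2\ \ll\ Q^2(\log Q)^3
\Big(\max_{Q/2\le q\le3Q}\E\,Y_q^2\ +\ Q^{-\eta}\Big).
\]
\end{prop}

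\subsection{Convolving by Many Fixed Forms}\ \\

\begin{proof}[Proof of Theorem \ref{thm:many}]
Let $f$, of level $q$, be one of the forms counted in the theorem. Let
$S_{i,q}(f)$ and $M_i(f)$ be the results of replacing $\lambda$ by $\lambda_f$ in
the sums \eqref{eq:S} and \eqref{eq:Mcoeff}. The terms of \eqref{eq:S} with
$q\mid a$ are negligible, because $N_q\ll Q^{8/5}$. As the root number is $+1$,
\eqref{eq:dirichlet} and the approximate functional equation
\cite[Theorem 5.3]{IK} give
\[
0\ =\ L(\tfrac12,\Pi_i\times f)\ =\ 2S_{i,q}(f)+O(Q^{-B})\qquad(1\le i\le R).
\]
The integers $b$ in \eqref{eq:Mcoeff} are smaller than the prime $q$, so
$\lambda_f$ satisfies \eqref{eq:hecke} for them. Therefore
\[
Y(f)\ =\ \frac1R\sum_{i=1}^RS_{i,q}(f)M_i(f)-1\ =\ -1+O(Q^{-B}).
\]
By Propositions \ref{prop:model} and \ref{prop:level}, the number of such $f$ is
at most $Q^2$ times a small quantity. Since $|\F_Q|\asymp Q^2/\log Q$, their
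proportion is small.
\end{proof}

\subsection{Convolving the Two Families}\ \\

For $h\in\G_P$ with character of order $m$, let $r(h)$ be the largest prime
factor of $\varphi(m)$, and let $r(h)=1$ if $m\le2$. The following lemma is
proved in Appendix \ref{sec:app}.

\begin{lem}\label{lem:orders}
The proportion of $h\in\G_P$ with $r(h)\le y$ is small. For each prime $r$, the
proportion of $h\in\G_P$ with $r(h)=r$ is $O((\log P)^2/r)$.
\end{lem}

\begin{proof}[Proof of Theorem \ref{thm:main}]
First discard the pairs $(f,h)$ with $r(h)\le y$. By Lemma \ref{lem:orders} their
proportion is small. The remaining forms $h$ are generic.

Next discard the pairs with $\Q(f)\not\subset\Omega_{r(h)}$. For a given $f$,
Lemma \ref{lem:fields}(i) restricts $r(h)$ to a set of $O(\log Q)$ primes. Since
$r(h)>y$, Lemma \ref{lem:orders} shows that the proportion of such $h$ is
$O((\log Q)^3/y)$, which is small.

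Now fix $h$ with $r=r(h)>y$. Take $\sigma_1,\dots,\sigma_r$ as in Lemma
\ref{lem:fields}(ii), and let $\B=\{\Ad h^{\sigma_i}:1\le i\le r\}$. This set does
not depend on $f$, and it satisfies the hypotheses of Theorem \ref{thm:many}.
Suppose that $(f,h)$ is an even pair that has not been discarded, and that
$L(1/2,\Ad h\times f)=0$. As $\Q(f)\subset\Omega_r$, we have $f^{\sigma_i}=f$ for
every $i$. By Theorem \ref{thm:galois}, $L(1/2,\Pi\times f)=0$ for every
$\Pi\in\B$, and by Lemma \ref{lem:sign} all of these $L$-functions have root
number $+1$. By Theorem \ref{thm:many} the proportion of such $f$ is small,
uniformly in $h$.

Up to a small error, half of all pairs are even. This proves the first assertion.
The other pairs have vanishing central value, and \eqref{eq:half} follows.
\end{proof}

\begin{proof}[Proof of Corollaries \ref{cor:rank} and \ref{cor:triple}]
The order of vanishing of $L(s,\Ad h\times f)$ at $s=1/2$ is $O(\log Q)$
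\cite[Proposition 5.7]{IK}. Together with Theorem \ref{thm:main}, this gives
Corollary \ref{cor:rank}.

For Corollary \ref{cor:triple} we use the factorization
$L(s,h\times\bar h\times f)=L(s,\Ad h\times f)L(s,f)$. Kowalski, Michel and
VanderKam \cite{KMV1} proved that $L(s,f)$ has a simple central zero for a
proportion at least $7/16-o(1)$ of the weight $2$ newforms of prime level
$q\to\infty$. These forms have $\varepsilon(f)=-1$, so by Lemma \ref{lem:sign}
the pair $(f,h)$ is even for every generic $h$. Theorem \ref{thm:main} then shows
that $L(1/2,\Ad h\times f)\ne0$ for almost all of these pairs.
\end{proof}

\section{Averaging Over the Level}\label{sec:level}

We prove Proposition \ref{prop:level}. Since we can afford to lose powers of
$\log Q$, we use positivity to pass from prime levels to all levels. The
Kloosterman sums that arise have moduli $cq$, and we sum over $q$ by the
Kuznetsov formula of level $c$. This exchange of $c$ and $q$ goes back to
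\cite{DI}, and is applied to low-lying zeros in \cite{BCL}.

\subsection{A Majorant for the Petersson Formula}\ \\

It is convenient to have a kernel that vanishes near $0$. Poincar\'e series of
compact support provide one.

\begin{lem}\label{lem:majorant}
There is a function $\omega\in C_c^\infty(\R^\times\times\R)$, depending only on
$k$, with the following property. Put
\begin{equation}\label{eq:Psi}
\Psi(x)\ =\ \int_\R e\big(-x(v+1/v)\big)\,\omega(v,1/x)\,dv\qquad(x>0),
\end{equation}
where $e(t)=e^{2\pi it}$. For a rapidly decaying real sequence $\xi$ and an
integer $q\ge1$, put
\[
\cK_q(\xi)\ =\ \sum_{m,n}\xi(m)\xi(n)\sum_{c\ge1}\frac{S(m,n;cq)}{cq}\,
\Psi\Big(\frac{\sqrt{mn}}{cq}\Big).
\]
Then $\sum_n\xi(n)^2+\cK_q(\xi)\ge0$. If $q$ is prime and $f$ runs over the
newforms of weight $k$ and level $q$, then
\[
\sum_f\Big(\sum_n\xi(n)\lambda_f(n)\Big)^2\ \ll\
q(\log q)^3\Big(\sum_n\xi(n)^2+\cK_q(\xi)\Big).
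\]
\end{lem}

\begin{proof}
We work on $\mathrm{PSL}_2(\R)$, with upper unipotent subgroup $\mathcal N$. Let
$\psi\ge0$ be a smooth, even, non-zero function on $\R^2$ supported near
$(0,\pm1)$, and set
\[
F\begin{pmatrix}a&b\\c&d\end{pmatrix}=e(b/d)\,\psi(c,d),\qquad
g_n=\begin{pmatrix}\sqrt n&0\\0&1/\sqrt n\end{pmatrix},\qquad
w_x=\begin{pmatrix}0&-x\\1/x&0\end{pmatrix}.
\]
We scale $\psi$ so that $|F|$ has $L^2$ norm $1$ on
$\mathcal N\backslash\mathrm{PSL}_2(\R)$. Define
\[
\mathcal P_n(g)\ =\ n^{-1/2}\sum_{\gamma\in\Gamma_\infty\backslash\Gamma_0(q)}F(g_n\gamma g).
\]
Unfolding and the Bruhat decomposition give
\[
\langle\mathcal P_m,\mathcal P_n\rangle\ =\ \delta_{m,n}
+\sum_{c\ge1}\frac{S(m,n;cq)}{cq}\,\Psi\Big(\frac{\sqrt{mn}}{cq}\Big),\qquad
\Psi(x)=\frac1x\int F(w_xg)\overline{F(g)}\,dg .
\]
In terms of the entries of $g$, Haar measure is a multiple of $db\,dc\,dd/|d|$,
and the last integrand is $e(-x^2d/b-b/d)\,\psi(a/x,b/x)\,\psi(c,d)$ with
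$a=(1+bc)/d$. The substitution $b=xvd$ gives \eqref{eq:Psi}, where
$\omega(v,t)$ is a constant multiple of
$\iint\psi(t/d+vc,vd)\,\psi(c,d)\,dc\,dd$. Thus
\[
\sum_n\xi(n)^2+\cK_q(\xi)\ =\ \Big\|\sum_n\xi(n)\mathcal P_n\Big\|^2\ \ge\ 0 .
\]

The lift of a newform $f$ to the group is
$\tilde f(g)=\sum_n\lambda_f(n)n^{-1/2}W_k(g_ng)$, where $W_k$ is the Whittaker
function of weight $k$. Unfolding gives
$\langle\tilde f,\mathcal P_n\rangle=\lambda_f(n)\langle W_k,F\rangle$. Since
$W_k$ is non-zero at the identity, $\langle W_k,F\rangle\ne0$ if the support of
$\psi$ is small enough. For prime $q$ we have
$\|\tilde f\|^2\asymp qL(1,\mathrm{sym}^2f)\ll q(\log q)^3$. The last assertion
is now Bessel's inequality.
\end{proof}

Note that $\Psi$ vanishes near $0$. We also need its Bessel transforms.

\begin{lem}\label{lem:transform}
Let $x_0\gg1$, let $H$ be smooth and supported in a fixed compact subset of
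$(0,\infty)$, and let $\Phi(x)=\Psi(x)H(x/x_0)$. For every integer $j\ge0$,
\[
\widehat\Phi(u)\ \ll_j\ \big(1+|t_u|^2/x_0\big)^{-j}\max_{i\le2j}\|H^{(i)}\|_\infty .
\]
\end{lem}

\begin{proof}
Put $E=e(-x(v+1/v))$. A direct computation shows that
$\cD E=(v\partial_v)^2E$. Hence for any smooth amplitude $a(v,x)$,
\[
\cD(Ea)\ =\ a\,(v\partial_v)^2E-4\pi ix(v+1/v)\,E\,(x\partial_x)a+E\,(x\partial_x)^2a .
\]
We apply this $j$ times to $\Phi(x)=\int E\,\omega(v,1/x)H(x/x_0)\,dv$, each time
integrating the first term by parts in $v$. Every step multiplies the bounds for
the amplitude and its derivatives under $\partial_v$ and $x\partial_x$ by
$O(x_0)$. So $\cD^j\Phi\ll x_0^j\max_{i\le2j}\|H^{(i)}\|_\infty$. The operator
$\cD$ is symmetric for $dx/x$, so \eqref{eq:bessel} gives
$(-4t_u^2)^j\widehat\Phi(u)=\int(\cD^j\Phi)\cJ_u\,dx/x$. As $\cJ_u\ll1$ on the
support of $\Phi$, the lemma follows from this identity and its case $j=0$.
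\end{proof}

\subsection{A Mean Square over the Dual Spectrum}\ \\

\begin{lem}\label{lem:dual}
Fix $W\in C_c^\infty(0,\infty)$. Let $\Pi\in\B$ and $A=A_\Pi$. Let $a,c\le Q^2$
and $b,e\le2Q^\eta$ be positive integers, and let $1/2\le N\le Q^2$. For
$\tau\in\R$ and $T\ge1$,
\[
\int_{(c),\,|t_u|\le T}\Big|\sum_n\frac{A(a,en)\rho_u(bn)}{n^{1/2+i\tau}}\,
W\Big(\frac nN\Big)\Big|^2du\ \ll\ (QT)^{O(\eta)}(1+|\tau|)^C\,c^{1/2}p^2T^3 .
\]
\end{lem}

\begin{proof}
\emph{Reduction to $L$-functions.} Apply \eqref{eq:old} to each $\pi$. The
condition $d\mid bn$ means that $d_1\mid n$, where $d_1=d/(b,d)$, and we have
$d/d_1\le b$. With $b_1=b/(b,d)$, the contribution of $\pi$ is therefore
\begin{equation}\label{eq:onepi}
\ll\ Q^{O(\eta)}|\rho_\pi|^2\max_{d\mid c}
\Big|\sum_n\frac{A(a,ed_1n)\lambda_\pi(b_1n)}{n^{1/2+i\tau}}\,
W\Big(\frac{d_1n}N\Big)\Big|^2 .
\end{equation}
Write
\[
\sum_n\frac{A(a,ed_1n)\lambda_\pi(b_1n)}{n^s}\ =\ L(s,\Pi\times\pi)\prod_\ell H_\ell(s).
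\]
Suppose that $\ell\nmid abcep$, and let $\beta^{\pm1}$ be the Satake parameters
of $\pi$ at $\ell$. Using
$\lambda_\pi(\ell^j)=(\beta^{j+1}-\beta^{-j-1})/(\beta-\beta^{-1})$ and summing
over $j$, we find
\[
H_\ell(s)\ =\ 1-A(1,\ell)\ell^{-2s}+\lambda_\pi(\ell)\ell^{-3s}.
\]
At the other primes we estimate the local series and the inverse of the local
$L$-factor trivially. For $\Re s\ge1/2$ this gives
$H_\ell(s)\ll(1+\ord_\ell(abce))^C\ell^{\ord_\ell(b)/4}$. So $\prod_\ell H_\ell(s)$
is holomorphic and $\ll Q^{O(\eta)}$ for $\Re s\ge1/2+\eta$. Since $\Pi$ is
cuspidal, $L(s,\Pi\times\pi)$ is entire, also when $\pi$ is Eisenstein. By Mellin
inversion and Cauchy's inequality, \eqref{eq:onepi} is
\begin{equation}\label{eq:toL}
\ll\ Q^{O(\eta)}\int_\R|\rho_\pi|^2\,
\big|L(\tfrac12+\eta+iv,\Pi\times\pi)\big|^2\,\frac{dv}{(1+|v-\tau|)^B}.
\end{equation}

\emph{The mean square of the $L$-functions.} Fix $c'\mid c$, and let $\pi$ have
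conductor $c'$ and spectral parameter at most $T$ in modulus. By \cite{BH}, the
analytic conductor of the $L$-value in \eqref{eq:toL} is $O(\cC)$, where
\[
\cC\ =\ c'^{\,3}p^4T^6(1+|v|)^6 .
\]
Let $\gamma_\pi(n)$ be the Dirichlet coefficients of $L(s,\Pi\times\pi)$, which
are real. Truncate both sums in the approximate functional equation at
$\cC^{1/2+\eta}$, and then write their weights as Mellin integrals. This gives
\[
L(\tfrac12+\eta+iv,\Pi\times\pi)\ \ll\ 1+\cC^{O(\eta)}\int_\R
\Big|\sum_{n\le\cC^{1/2+\eta}}\frac{\gamma_\pi(n)}{n^{1/2+2\eta+iv'}}\Big|\,
e^{-|v-v'|}\,dv' .
\]
Here
\[
\gamma_\pi(n)\ =\ \sum_{\substack{p^jg^2m=n\\(gm,p)=(g,c')=1}}
\gamma_\pi(p^j)A(g,m)\lambda_\pi(m),\qquad
\gamma_\pi(p^j)\ll(1+j)^5p^{j/4}.
\]
For fixed $j$ and $g$, apply \eqref{eq:sieve} at level $c'$ to the sum over $m$,
keeping only the newforms. Then sum over $j$ and $g$ by Minkowski's inequality;
both sums converge. It follows that the sum (or integral) of
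$|\rho_\pi|^2|L(\frac12+\eta+iv,\Pi\times\pi)|^2$ over these $\pi$ is
\[
\ll\ \cC^{O(\eta)}\big(T^2+\cC^{1/2}/c'\big)\ \ll\
\cC^{O(\eta)}\,c'^{\,1/2}p^2T^3(1+|v|)^3 .
\]
Insert this in \eqref{eq:toL} and sum over $c'\mid c$.
\end{proof}

\subsection{The Sum of Kloosterman Sums}\ \\

\begin{proof}[Proof of Proposition \ref{prop:level}]
Fix a smooth function $w\ge0$, supported in $[1/2,3]$ and equal to $1$ on
$[1,2]$. By Lemma \ref{lem:majorant},
\[
\sum_{f\in\F_Q}Y(f)^2\ \ll\ Q(\log Q)^3\sum_{q\ge1}w(q/Q)
\big(\E\,Y_q^2+\cK_q(\xi_q)\big),
\]
where $q$ now runs over all integers. We shall prove that
\begin{equation}\label{eq:goal}
\sum_{q\ge1}w(q/Q)\,\cK_q(\xi_q)\ \ll\ Q^{3/4+O(\eta)}p^5 .
\end{equation}
As $p\le2Q^\delta$ and $\delta<1/20$, this is $O(Q^{1-\eta})$ when $\eta$ is
small enough, and the proposition follows.

By \eqref{eq:hecke}, \eqref{eq:S} and \eqref{eq:Mcoeff},
\[
S_{i,q}M_i\ =\ \sum_{a,b,e}\frac{m_i(be)}{a\sqrt e}
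\sum_n\frac{A_i(a,en)}{\sqrt n}\,V\Big(\frac{a^2en}{N_q}\Big)\lambda(bn).
\]
Split the sum over $n$ by a smooth dyadic partition of unity. Apart from
negligible terms, $Y_q$ becomes a linear combination of sums
\begin{equation}\label{eq:block}
\sum_n\frac{A(a,en)}{\sqrt n}\,H\Big(\frac nN,\frac qQ\Big)\lambda(bn),
\qquad b,e\le2Q^\eta,\quad a^2N\ll Q^{3/2+\eta}p^2 .
\end{equation}
Here $A$ is one of the $A_i$, and $H$ is smooth with bounded derivatives and is
supported in $[1,2]$ in its first variable. The constant term of \eqref{eq:Y} is
also of this form, with $a=b=e=1$ and $N=2/3$. The coefficients of the linear
combination do not depend on $q$, and their absolute values have sum
$O(Q^{2\eta})$. So it suffices to prove \eqref{eq:goal} for the contribution of
one pair of sums \eqref{eq:block}. We mark the data of the second sum with a
prime.

Put
\[
D\ =\ \frac{\sqrt{bb'NN'}}Q\ \ll\ Q^{1/2+2\eta}p^2 .
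\]
For a given $c$, put $x_0=D/c$ and $x=\sqrt{bb'mn}/(cq)$, so that
$q/Q=(mn/NN')^{1/2}x_0/x$. The contribution of $c$ then has the form
\[
\sum_{m,n}\frac{A(a,em)A'(a',e'n)}{\sqrt{mn}}\sum_{q\ge1}
\frac{S(bm,b'n;cq)}{cq}\,\Psi(x)\,H^*\Big(\frac mN,\frac n{N'},\frac x{x_0}\Big),
\]
where $H^*$ has bounded derivatives and is supported in a fixed compact subset of
$(0,\infty)^3$. Since $\Psi$ vanishes near $0$, we may assume that $x_0\gg1$,
that is, $c\ll D$.

Choose $W\in C_c^\infty(0,\infty)$ equal to $1$ on $[1,2]$. By Mellin inversion
in the first two variables,
\[
H^*(s,s',t)\ =\ W(s)W(s')\iint s^{i\tau}s'^{\,-i\tau'}H_{\tau,\tau'}(t)\,d\tau\,d\tau',
\]
where $H_{\tau,\tau'}$ and its derivatives are $O((1+|\tau|+|\tau'|)^{-B})$.
Apply \eqref{eq:kuz} to the sum over $q$, with
$\Phi(x)=\Psi(x)H_{\tau,\tau'}(x/x_0)$. The sums over $m$ and $n$ separate, and
up to complex conjugation each is of the kind treated in Lemma \ref{lem:dual}. We
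divide the spectrum into dyadic ranges, and use Lemma \ref{lem:transform},
Cauchy's inequality and Lemma \ref{lem:dual}. After integration over $\tau$ and
$\tau'$, the contribution of $c$ is
\[
\ll\ \sum_{T=1,2,4,\dots}\frac{(QT)^{O(\eta)}c^{1/2}p^2T^3}{(1+T^2/x_0)^{2}}
\ \ll\ Q^{O(\eta)}c^{1/2}p^2x_0^{3/2}\ =\ Q^{O(\eta)}\,\frac{D^{3/2}p^2}c .
\]
Summing over $c\ll D$ gives $Q^{O(\eta)}D^{3/2}p^2\ll Q^{3/4+O(\eta)}p^5$, which
is \eqref{eq:goal}.
\end{proof}

\appendix

\section{Orders of Characters of Prime Modulus}\label{sec:app}

We prove Lemma \ref{lem:orders}. For each character $\chi$ modulo $p$ with
$\chi(-1)=(-1)^\kappa$, there are $(\kappa-1)p/12+O(1)$ newforms of weight
$\kappa$, level $p$ and character $\chi$. Up to a bounded factor, we may
therefore compute proportions by choosing $p$ uniformly among the primes in
$[P,2P]$, and then choosing $\chi$ uniformly among the characters of the right
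parity. We may also let $p-1$ range over all integers in $[P-1,2P]$, at the cost
of a factor $O(\log P)$.

An integer is \emph{$t$-smooth} if it has no prime factor greater than $t$. For
large $t$, Rankin's trick gives
\begin{equation}\label{eq:rankin}
\sum_{\substack{n\ge x\\ n\ t\text{-smooth}}}\frac1n\ \le\
x^{-1/\log t}\prod_{\ell\le t}\big(1-\ell^{-1+1/\log t}\big)^{-1}\ \ll\
x^{-1/\log t}(\log t)^C .
\end{equation}
Note that $\log P/\log z=\log z/\log y=(\log P)^{1/4}$. Taking $(x,t)=(P-1,z)$ in
\eqref{eq:rankin}, we see that $p-1$ is $z$-smooth for only a small proportion of
$p$. Taking $(x,t)=(z-1,y)$, we see that the sum of $1/\ell$ over the primes
$\ell>z$ with $\ell-1$ being $y$-smooth is small. So only a small proportion of
$p$ have $p-1$ divisible by such a prime.

For every other $p$, there is a prime $\ell>z$ dividing $p-1$ such that $\ell-1$
has a prime factor greater than $y$. For all but a proportion $O(1/\ell)$ of the
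characters $\chi$, this prime $\ell$ divides the order $m$ of $\chi$. Then
$\ell-1$ divides $\varphi(m)$, and $r(h)>y$. This proves the first assertion.

If $r(h)=r$, then $r$ divides $\varphi(p-1)$. So either $r^2\mid p-1$, or $p-1$
has a prime factor of the form $jr+1$. The number of integers up to $2P$ with one
of these properties is at most
\[
\frac{2P}{r^2}+\sum_{j\le2P}\frac{2P}{jr}\ \ll\ \frac{P\log P}r .
\]
This proves the second assertion. \hfill$\Box$

\begin{thebibliography}{KMV2}

\bibitem[BCL]{BCL} S. Baluyot, V. Chandee and X. Li, \emph{Low-lying zeros of a
large orthogonal family of automorphic $L$-functions}, arXiv:2310.07606.

\bibitem[BM]{BM} V. Blomer and D. Mili\'cevi\'c, \emph{The second moment of
twisted modular $L$-functions}, Geom. Funct. Anal. \textbf{25} (2015), 453--516.

\bibitem[BTZ]{BTZ} F. Brumley, J. Thorner and A. Zaman, \emph{Zeros of
Rankin--Selberg $L$-functions at the edge of the critical strip}, J. Eur. Math.
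Soc. \textbf{24} (2022), 1471--1541; arXiv:1804.06402.

\bibitem[BH]{BH} C. J. Bushnell and G. Henniart, \emph{An upper bound on
conductors for pairs}, J. Number Theory \textbf{65} (1997), 183--196.

\bibitem[CLM]{CLM} V. Chandee, X. Li and M. B. Milinovich, \emph{One-level
densities of large even and odd orthogonal families of automorphic
$L$-functions}, arXiv:2605.17012.

\bibitem[Ch]{Ch} G. Chinta, \emph{Analytic ranks of elliptic curves over
cyclotomic fields}, J. Reine Angew. Math. \textbf{544} (2002), 13--24.

\bibitem[DI]{DI} J.-M. Deshouillers and H. Iwaniec, \emph{Kloosterman sums and
Fourier coefficients of cusp forms}, Invent. Math. \textbf{70} (1982), 219--288.

\bibitem[DM]{DM} E. Due\~nez and S. J. Miller, \emph{The effect of convolving
families of $L$-functions on the underlying group symmetries}, Proc. London Math.
Soc. (3) \textbf{99} (2009), 787--820.

\bibitem[GJ]{GJ} S. Gelbart and H. Jacquet, \emph{A relation between automorphic
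representations of $\GL(2)$ and $\GL(3)$}, Ann. Sci. \'Ecole Norm. Sup. (4)
\textbf{11} (1978), 471--542.

\bibitem[GPRV]{GPRV} S. P. Glasby, C. E. Praeger, K. Rosa and G. Verret,
\emph{Bounding the composition length of primitive permutation groups and
completely reducible linear groups}, J. London Math. Soc. (2) \textbf{98} (2018),
557--572; arXiv:1712.05520.

\bibitem[GS]{GS} A. Granville and K. Soundararajan, \emph{Large character sums},
J. Amer. Math. Soc. \textbf{14} (2001), 365--397.

\bibitem[IK]{IK} H. Iwaniec and E. Kowalski, \emph{Analytic Number Theory}, AMS
Colloquium Publications \textbf{53}, AMS, Providence, 2004.

\bibitem[ILS]{ILS} H. Iwaniec, W. Luo and P. Sarnak, \emph{Low lying zeros of
families of $L$-functions}, Inst. Hautes \'Etudes Sci. Publ. Math. \textbf{91}
(2000), 55--131.

\bibitem[IS]{IS} H. Iwaniec and P. Sarnak, \emph{The non-vanishing of central
values of automorphic $L$-functions and Landau--Siegel zeros}, Israel J. Math.
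\textbf{120} (2000), 155--177.

\bibitem[KaSa]{KaSa} N. Katz and P. Sarnak, \emph{Zeroes of zeta functions and
symmetry}, Bull. Amer. Math. Soc. \textbf{36} (1999), 1--26.

\bibitem[Kh]{Kh} R. Khan, \emph{Simultaneous non-vanishing of
$\GL(3)\times\GL(2)$ and $\GL(2)$ $L$-functions}, Math. Proc. Cambridge Philos.
Soc. \textbf{152} (2012), 535--553.

\bibitem[KMV1]{KMV1} E. Kowalski, P. Michel and J. VanderKam, \emph{Non-vanishing
of high derivatives of automorphic $L$-functions at the center of the critical
strip}, J. Reine Angew. Math. \textbf{526} (2000), 1--34.

\bibitem[KMV2]{KMV2} E. Kowalski, P. Michel and J. VanderKam,
\emph{Rankin--Selberg $L$-functions in the level aspect}, Duke Math. J.
\textbf{114} (2002), 123--191.

\bibitem[Py]{Py} L. Pyber, \emph{Asymptotic results for permutation groups}, in
\emph{Groups and Computation}, DIMACS Ser. Discrete Math. Theoret. Comput. Sci.
\textbf{11}, AMS, Providence, 1993, 197--219.

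\bibitem[RaSo]{RaSo} M. Radziwi\l\l\ and K. Soundararajan, \emph{Moments and
distribution of central $L$-values of quadratic twists of elliptic curves},
Invent. Math. \textbf{202} (2015), 1029--1068.

\bibitem[Ra]{Ra} A. Raghuram, \emph{On the special values of certain
Rankin--Selberg $L$-functions and applications to odd symmetric power
$L$-functions of modular forms}, Int. Math. Res. Not. (2010), no. 2, 334--372.

\bibitem[Ro]{Ro} D. Rohrlich, \emph{On $L$-functions of elliptic curves and
cyclotomic towers}, Invent. Math. \textbf{75} (1984), 409--423.

\bibitem[SST]{SST} P. Sarnak, S. W. Shin and N. Templier, \emph{Families of
$L$-functions and their symmetry}, in \emph{Families of Automorphic Forms and the
Trace Formula}, Springer, 2016, 531--578.

\bibitem[Su]{Su} B. Sun, \emph{The nonvanishing hypothesis at infinity for
Rankin--Selberg convolutions}, J. Amer. Math. Soc. \textbf{30} (2017), 1--25.

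\bibitem[Yo]{Yo} M. P. Young, \emph{Explicit calculations with Eisenstein
series}, J. Number Theory \textbf{199} (2019), 1--48.

\end{thebibliography}
\end{document}
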